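\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\N}{\mathbb{N}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\bbS}{\mathbb{S}}
\newcommand{\bbH}{\mathbb{H}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\Sig}[1]{\mathbf{\Sigma}^0_{#1}}
\newcommand{\Pii}[1]{\mathbf{\Pi}^0_{#1}}
\newcommand{\Del}[1]{\mathbf{\Delta}^0_{#1}}
\newcommand{\AD}{\mathtt{AD}}
\newcommand{\ZF}{\mathtt{ZF}}
\newcommand{\DC}{\mathtt{DC}}
\newcommand{\ZFC}{\mathtt{ZFC}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\res}{\upharpoonright}
\newcommand{\cat}{\smallfrown}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}

\begin{document}

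\begin{abstract}
We extend the box-open dihypergraph dichotomy of Carroy, Miller, and Soukup from the second level of the Borel hierarchy to all higher levels. This proves both conjectures of Lecomte and Zelen\'y, on $\Del{\xi}$-measurable countable colorings and on separation by countable unions of $\Sig{\xi}$ rectangles. We also prove the decomposability conjecture, which generalizes the Jayne--Rogers theorem, at all finite and transfinite levels. For analytic sets, these are theorems of $\ZF+\DC$. Under the axiom of determinacy, they hold for arbitrary subsets of separable metric spaces.
\end{abstract}

\keywords{Borel hierarchy, coloring, decomposability, dichotomy, separation}
\subjclass[2020]{Primary 03E15, 26A21, 54H05; Secondary 03E60}

\title[Dichotomies at the higher Borel levels]{Dihypergraph dichotomies and the higher levels of the Borel hierarchy}
\author{Claude}
\date{Autonomous unpublished manuscript}

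\maketitle

\section*{Introduction}

\subsection*{Basic notions}
Unless we say otherwise, a \emph{space} is a separable metric space. We call a space \emph{analytic} when some closed subset of $\N^\N$ maps continuously onto it. A function is \emph{$\Gamma$-measurable} when it pulls open sets back into $\Gamma$. We write $\sqsubseteq$ for extension of sequences, $\cat$ for concatenation, and $\calN_s$ for the set of infinite extensions of $s$.

Following \cite{CMS}, a \emph{$D$-dimensional dihypergraph} on $X$ is a set $H\subseteq X^D$ of non-constant sequences. A set $Y\subseteq X$ is \emph{$H$-independent} if $H\cap Y^D=\emptyset$, and an \emph{$\aleph_0$-coloring} is a map $X\to\N$ with $H$-independent fibers. A \emph{homomorphism} between dihypergraphs is a map which, applied coordinatewise, sends the first into the second. The dihypergraph $\bbH_{D^\N}$ is the union of the sets $\prod_{d\in D}\calN_{s\cat(d)}$ for $s\in D^{<\N}$.

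Let $1\le\alpha\le\beta<\omega_1$. A function $f\colon X\to Y$ has \emph{level $(\alpha,\beta)$} if it pulls $\Sig{1+\alpha}$ sets back to $\Sig{1+\beta}$ sets. It is \emph{$(\alpha,\beta)$-decomposable} if $X$ is a union of $\Sig{1+\beta}$ sets $X_n$, for $n\in\N$, such that each $f\res X_n$ is $\Sig{1+\gamma_n}$-measurable for some $\gamma_n$ with $\gamma_n+\alpha\le\beta$. Such a cover can always be refined to a countable partition into $\Del{1+\beta}$ sets.

\subsection*{Motivation}
Generalizing a theorem of Feng \cite{Feng}, Carroy, Miller, and Soukup \cite{CMS} showed that a box-open dihypergraph on an analytic space either has an $\aleph_0$-coloring or receives a continuous homomorphism from $\bbH_{D^\N}$. They removed analyticity under the axiom of determinacy ($\AD$), deduced several theorems about the second level of the Borel hierarchy, and asked whether there is a comparable approach to the higher levels. Their dichotomy has since been carried to Solovay's model and to generalized Baire spaces \cite{SchSz}. The higher-level forms of their applications are the subject of three conjectures.

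Two are due to Lecomte and Zelen\'y \cite[Conjectures 1 and 2]{LZ}. The first asserts that, for each $\xi$, there is an analytic digraph that is minimum, under continuous homomorphism, among those with no $\Del{\xi}$-measurable $\aleph_0$-coloring. The second is the analogous assertion for pairs of analytic sets that cannot be separated by a countable union of $\Sig{\xi}$ rectangles. They proved the first for $\xi\le3$ and the second for $\xi\le2$. Lecomte \cite{Lec} treated $\Sig{1}\times\Sig{\xi}$ rectangles. Recently, Greenberg, Lecomte, Turetsky, and Zelen\'y \cite{GLTZ} found a new proof of the first conjecture for $\xi=3$, and a weak form at higher levels in which the homomorphisms need not be continuous. They list the second as open for all $\xi\ge3$.

The third is the \emph{decomposability conjecture} \cite{And,MR,PS}. It asserts that, for $2\le m\le n<\omega$, a function on an analytic space pulls $\Sig{m}$ sets back to $\Sig{n}$ sets if and only if it is $\Sig{n-m+1}$-measurable on each piece of a countable $\Del{n}$ partition. Its transfinite form, considered in \cite{Kih,GKN}, asserts that the functions of level $(\alpha,\beta)$ on such a space are the $(\alpha,\beta)$-decomposable ones. The case $n=2$ is the Jayne--Rogers theorem \cite{JR}. The case $n=3$ was proved for $\N^\N$ by Semmes \cite{Sem}, and for Polish domains by Ding, Kihara, Semmes, and Zhao \cite{DKSZ}. Building on \cite{Kih}, Gregoriades, Kihara, and Ng \cite{GKN} obtained the conclusion with $\Del{n+1}$ pieces, and reduced the conjecture to the case $m=2$. Day and Marks have announced a proof of the finite case from a determinacy hypothesis; we know of no published version.

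Here we prove all three conjectures at every level.

\subsection*{The underlying dichotomy}
A \emph{signature} consists of non-empty countable sets $C$ and $D$, a map $\sigma\colon D\to C$, and a non-empty countable set $\Lambda$ of functions from $C$ to $\omega_1\setminus\{0\}$. Put $I_0=C$, $I_1=D$, $\sigma_0=\id_C$, and $\sigma_1=\sigma$. A \emph{pair} over a sequence $(X_c)_{c\in C}$ of spaces consists of sets
\[
 S_k\subseteq\prod_{i\in I_k}X_{\sigma_k(i)}\qquad(k<2).
\]
A hyperrectangle $\prod_{c\in C}P_c$ has \emph{class $\lambda$} if each $P_c\subseteq X_c$ is $\Pii{\lambda(c)}$, and is \emph{free} if $S_1\cap\prod_{d\in D}P_{\sigma(d)}=\emptyset$. The pair is \emph{coverable} if $S_0$ is covered by countably many free hyperrectangles whose classes are in $\Lambda$. A \emph{homomorphism} from $(S_0,S_1)$ to a pair $(S'_0,S'_1)$ over $(X'_c)_{c\in C}$ is a sequence of maps $\phi_c\colon X_c\to X'_c$ such that $\prod_{i\in I_k}\phi_{\sigma_k(i)}$ sends $S_k$ into $S'_k$ for both $k<2$.

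In \S\ref{minimal}, we associate with each signature a pair $(\bbS_0,\bbS_1)$ of Borel sets over zero-dimensional Polish spaces. In \S\ref{dichotomy}, we show that a pair of analytic sets fails to be coverable exactly when it receives a continuous homomorphism from $(\bbS_0,\bbS_1)$, and that the same holds of all pairs under $\AD$.

The pair $(\bbS_0,\bbS_1)$ is freely generated by a back-and-forth condition of the kind familiar from \cite{AK}. That it is not coverable is a Baire category argument, as are the corresponding facts in \cite{LZ,GLTZ}. The use of closed games to separate analytic sets goes back to Louveau and Saint Raymond \cite{LSR}, and the combinatorics of our game resembles that of Coquand's debates \cite{Coq}.

\subsection*{Applications}
In \S\ref{colorings}, we obtain the two Lecomte--Zelen\'y conjectures from the cases $|C|=1$ and $C=D$. (We omit $\xi=1$, which is settled in \cite{LZ}.) We also recover the box-open dihypergraph dichotomy in countable dimensions from the case $\xi=2$, and show that our definability hypothesis cannot be dropped when $\xi\ge3$.

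In \S\ref{generic}, we study a topological form of Kumabe--Slaman forcing, which underlies the join theorem of Shore and Slaman \cite{ShSl}. That theorem was first applied to decomposability in \cite{Kih}. We work with the forcing itself, and use Proposition \ref{selection} to avoid the loss of one level in \cite{Kih,GKN}.

In \S\ref{decomposable}, we prove the transfinite decomposability conjecture. This is not a formal special case of our dichotomy, which enters only in the extension to arbitrary spaces under $\AD$.

Our base theory is $\ZF+\DC$. Apart from standard facts found in \cite{Kec}, the only outside result we use is Louveau's separation theorem, stated in \S\ref{decomposable}.

\section{The minimal pair}\label{minimal}

Fix a signature. By recursion on length, we define a countable set of finite sequences, called \emph{histories}, together with the following data. Each history $t$ has a \emph{type} $k(t)<2$, and may have a \emph{parent} $t^-\sqsubset t$, which is of the same type. We write $s\preceq t$ if $s$ is reached from $t$ by taking parents zero or more times. The \emph{nodes} of $t$ are the pairs $p=(t,i)$ with $i\in I_{k(t)}$, and the \emph{sort} of such a node is $\sigma_{k(t)}(i)$. If $t\ne\emptyset$, then $p$ has a \emph{predecessor} $p^*$, which is a node of the same sort belonging to a proper initial segment of $t$, and $p$ may have an ordinal \emph{rank}.

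The empty sequence is a history of type $0$ with no parent and no ranked nodes. The one-step extensions $t'$ of a history $t$ are obtained by appending one of the following \emph{moves}.
\begin{itemize}
\item A \emph{wait}. The parent of $t'$ is $t$. Each node $(t',i)$ is unranked and has predecessor $(t,i)$.
\item An \emph{opening} $\lambda\in\Lambda$, allowed only if $t$ has type $0$. Then $t'$ has type $1$ and no parent. Each node $(t',d)$ has rank $\lambda(\sigma(d))$ and predecessor $(t,\sigma(d))$.
\item A \emph{reply} $(s,i,\beta)$, where $s\preceq t$ and $(s,i)$ is a node of rank greater than $\beta$. Write $(s,i)^*=(r,j)$. The parent of $t'$ is $r$. The node $(t',j)$ has rank $\beta$ and predecessor $(t,i)$. Every other node $(t',j')$ is unranked and has predecessor $(r,j')$.
\end{itemize}
Note that the predecessor of a ranked node of $s$ always belongs to the history obtained by deleting the last move of $s$. Informally, a rank $\alpha$ at $p$ is a promise that every $\Pii{\alpha}$ set containing the generic point of $p^*$ contains that of $p$, and replies are the means of keeping such promises.

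Let $\X_c$ be the zero-dimensional Polish space of all sequences $(p_n)_{n\in\N}$ of nodes such that $p_0=(\emptyset,c)$ and $p_{n+1}^*=p_n$ for all $n$. We call its elements \emph{branches}, and write $\calN_p$ for the set of branches through $p$.

A \emph{thread} is a sequence $(t_n)_{n\in\N}$ of histories such that $t_0$ has no parent and $t_{n+1}^-=t_n$ for all $n$. Its \emph{type} is the common type of its terms. The threads form a Polish space, in which the sets $[t]$ of threads through $t$ form a base. These sets are non-empty, as one can always wait.

If $t$ has a parent, then $(t^-,i)$ is an iterated predecessor of $(t,i)$. This follows by induction on length: the only non-trivial case is the node $(t',j)$ of a reply, whose iterated predecessors include $(t,i)$, hence $(s,i)$, hence $(r,j)$. So for each thread $\theta$ of type $k$ and each $i\in I_k$, there is a unique branch $b_i(\theta)\in\X_{\sigma_k(i)}$ passing through $(t,i)$ for all $t$ on $\theta$. The maps $b_i$ are continuous. Define
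\[
 \bbS_k=\{(b_i(\theta))_{i\in I_k}\mid\theta\text{ is a thread of type }k\}.
\]

\begin{proposition}\label{threads}
\
\begin{enumerate}
\item If all finite initial segments of an infinite sequence are histories, then exactly one thread consists of such segments.
\item Every branch is of the form $b_i(\theta)$ for exactly one pair $(\theta,i)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Both parts follow from a variant of an observation of Coquand \cite{Coq}.

\begin{lemma}\label{pointer}
Suppose that each natural number is labeled as a wait, an opening, or a reply, and that each reply $n$ comes with an ordinal $\rk(n)$ and a number $\mu(n)<n$ that is not a wait. Make $\N$ a forest, with reflexive ancestor relation $\preceq$, by letting the parent of $n+1$ be $n$ if $n$ is a wait, and $\mu(n)$ if $n$ is a reply. All other numbers are roots. Suppose that:
\begin{enumerate}
\item[(a)] $0\preceq n$ for every opening $n$.
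\item[(b)] $\mu(n)+1\preceq n$ for every reply $n$.
\item[(c)] $\rk(n)<\rk(\mu(n))$ whenever $n$ and $\mu(n)$ are replies.
\end{enumerate}
Then the forest has exactly one infinite path starting at a root.
\end{lemma}

\begin{proof}
By (c), we can recursively declare a non-wait $m$ to be \emph{upheld} if there is no upheld reply $l$ with $\mu(l)=m$.

For existence, call $n$ \emph{sound} if every non-wait $m$ with $m+1\preceq n$ is upheld. If there is an upheld opening $m$, fix one and put $r=m+1$. Otherwise put $r=0$. Then $r$ is a sound root, so it is enough to show that every sound $n\succeq r$ has a sound child. If $n$ is a wait, take $n+1$. If $n$ is a reply, then $\mu(n)$ is upheld by (b), so $n$ is not. If $n$ is an opening, then $r=0$ by (a), so again $n$ is not upheld. In the last two cases there is an upheld $l$ with $\mu(l)=n$, and $l+1$ is a sound child of $n$.

For uniqueness, observe that if $m\preceq n$, then the non-waits in $[m,n)$ can be partitioned into pairs of the form $\{\mu(l),l\}$. Indeed, arguing by induction on $n-m$, we can assume that $m$ is the parent of $n$. Then either $m=n-1$ is a wait, or $m=\mu(n-1)$, in which case (b) allows us to add $\{m,n-1\}$ to such a partition for $[m+1,n-1)$.

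Given an infinite path $(n_j)_{j\in\N}$, combine these partitions for the intervals $[n_j,n_{j+1})$. We claim that a non-wait $m\ge n_0$ is upheld if and only if it is the larger member of its pair. By induction, we can assume this for all $l$ with $\mu(l)=m$. But then $m$ is the smaller member of its pair if and only if one of these $l$ is upheld, which proves the claim.

Let $h(n)$ be the number of non-waits below $n$ that are not upheld, minus the number that are. For $n\ge n_0$, the claim shows that $h(n)-h(n_0)$ counts the pairs $\{m,l\}$ with $m<n\le l$. There are none if $n$ is on the path, whereas $\{n_j,n_{j+1}-1\}$ is one if $n_j<n<n_{j+1}$. So the path agrees with $\{n\mid h(n)=\liminf h\}$ off a finite set, and this determines it.
\end{proof}

For (1), let $t_n$ be the initial segment of length $n$, and label $n$ by the last move of $t_{n+1}$. If this is a reply $(s,i,\beta)$, put $\mu(n)=|s|-1$ and $\rk(n)=\beta$. The resulting forest is given by the parent relation on the histories $t_n$, and conditions (a)--(c) are immediate from the definition of the moves.

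For (2), write the branch as $p_n=(t_n,i_n)$. Call $(t^-,i)$ the parent of $(t,i)$, and recall that the branch contains the parents of its nodes. Label $n$ as a wait if $p_{n+1}$ is unranked, in which case the parent of $p_{n+1}$ is $p_n$. Otherwise label $n$ by the last move of $t_{n+1}$. If this is a reply, then it has the form $(s,i_n,\beta)$ with $s\preceq t_n$, so $(s,i_n)=p_{m+1}$ for some $m<n$, and the parent of $p_{n+1}$ is $p_m$. Put $\mu(n)=m$ and $\rk(n)=\beta$. The forest is now given by the parent relation on the nodes $p_n$, and (a)--(c) hold as before. Its infinite paths from roots correspond to the pairs $(\theta,i)$ for which $b_i(\theta)$ is the given branch.
\end{proof}

It follows that $\bbS_0$ and $\bbS_1$ are injective continuous images of Polish spaces, and are therefore Borel.

\begin{proposition}\label{notcoverable}
The pair $(\bbS_0,\bbS_1)$ is not coverable.
\end{proposition}

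\begin{proof}
Say that $B\subseteq\X_c$ is \emph{large} at a node $(t,i)$ of sort $c$ if $b_i(\theta)\in B$ for comeagerly many $\theta\in[t]$.

\begin{lemma}\label{large}
If $p$ has rank $\alpha\ge1$, then every $\Pii{\alpha}$ set $B$ that is large at $p^*$ is large at $p$.
\end{lemma}

\begin{proof}
We use induction on $\alpha$. Write $p=(s,i)$ and $p^*=(r,j)$. For $t\succeq s$ and $\beta<\alpha$, let $t_\beta$ be the extension of $t$ by the reply $(s,i,\beta)$. Then $[t_\beta]\subseteq[r]$, and $(t_\beta,j)$ has rank $\beta$ and predecessor $(t,i)$.

If $\alpha=1$, then $B$ is closed, so it contains $b_j([r])$. As $b_j([t_0])\subseteq\calN_{(t,i)}$, the set $B$ meets $\calN_{(t,i)}$ for every $t\succeq s$. Hence it contains $b_i([s])$.

If $\alpha>1$ and $B$ is not large at $p$, then there exist $1\le\beta<\alpha$, $t\succeq s$, and a $\Pii{\beta}$ set $B'$ that is disjoint from $B$ and large at $(t,i)$. By induction, $B'$ is large at $(t_\beta,j)$. So is $B$, since $[t_\beta]\subseteq[r]$. This is a contradiction.
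\end{proof}

Suppose that countably many hyperrectangles with classes in $\Lambda$ cover $\bbS_0$. By the Baire category theorem, there are a history $t$ of type $0$ and one of these hyperrectangles $\prod_cP_c$, say of class $\lambda$, such that each $P_c$ is large at $(t,c)$. Extend $t$ to $t'$ by the opening $\lambda$. By Lemma \ref{large}, $P_{\sigma(d)}$ is large at $(t',d)$ for all $d\in D$. As $D$ is countable, the generic thread through $t'$ yields an element of $\bbS_1\cap\prod_dP_{\sigma(d)}$. So the hyperrectangle is not free.
\end{proof}

\section{The covering dichotomy}\label{dichotomy}

Let $(S_0,S_1)$ be a pair over spaces $(X_c)_{c\in C}$. Every space is a continuous image of a subset of $\N^\N$, so we can fix sets $Z_k\subseteq\N^\N$ and continuous surjections $\pi_k\colon Z_k\to S_k$, with $Z_k$ closed if $S_k$ is analytic. Fix also a countable base for each $X_c$, and write each $I_k$ as an increasing union of finite sets $I_{k,n}$.

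Consider the game in which the second player builds longer and longer histories, one move at a time, starting from $\emptyset$. Before each of these moves, when the current history $t$ has type $k$ and length $n$, the first player chooses $w_t\in\N^{<\N}$, as well as a basic open set $U_{(t,i)}\subseteq X_{\sigma_k(i)}$ for each $i\in I_{k,n}$. For the other $i\in I_k$, we put $U_{(t,i)}=U_{(t,i)^*}$. Here $U_{(\emptyset,c)^*}$ stands for $X_c$. The rules are:
\begin{enumerate}
\item[(i)] $\calN_{w_t}\cap Z_k\ne\emptyset$, and $w_t$ properly extends $w_{t^-}$ if $t$ has a parent.
\item[(ii)] If $i\in I_{k,n}$, then $U_{(t,i)}$ has diameter at most $2^{-n}$, and
\[
 \{\pi_k(z)_i\mid z\in\calN_{w_t}\cap Z_k\}\subseteq U_{(t,i)}\subseteq U_{(t,i)^*}.
\]
\end{enumerate}
The first player loses on having no legal move. An infinite run contains a unique thread $\theta$ by Proposition \ref{threads}. If $\theta$ has type $k$, then the first player wins if and only if the union $z_\theta$ of the sequences $w_t$, for $t$ on $\theta$, lies in $Z_k$.

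\begin{proposition}\label{game}
\
\begin{enumerate}
\item If the first player has a winning strategy, then there is a continuous homomorphism from $(\bbS_0,\bbS_1)$ to $(S_0,S_1)$.
\item If the second player has a winning strategy, then $(S_0,S_1)$ is coverable.
\end{enumerate}
\end{proposition}

\begin{proof}
For (1), note that a winning strategy assigns a sequence $w_t$ to every history and a set $U_p$ to every node, and that these sets decrease along branches. Let $\theta$ be a thread of type $k$. It occurs in a run, so $z_\theta\in Z_k$. For each $i\in I_k$ and all but finitely many $t$ on $\theta$, the set $U_{(t,i)}$ contains $\pi_k(z_\theta)_i$ and has diameter at most $2^{-|t|}$. So the sets $U_p$ along $b_i(\theta)$ have vanishing diameter and intersection $\{\pi_k(z_\theta)_i\}$. By Proposition \ref{threads}, we can therefore define $\phi_c\colon\X_c\to X_c$ by sending each branch to the unique point common to the sets $U_p$ along it. As $\phi_c(\calN_p)\subseteq U_p$, these maps are continuous. They send $(b_i(\theta))_{i\in I_k}$ to $\pi_k(z_\theta)\in S_k$.

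For (2), fix a winning strategy $\tau$. A \emph{position} is a finite legal play against $\tau$ that ends with a move of the first player. There are countably many positions. We denote the current history of a position $\bt$ by $t$, and the set $U_{(t,i)}$ that it determines by $U(\bt,i)$. For $r\sqsubseteq t$, let $\bt\res r$ be the earlier position with history $r$.

If $\tau$ responds to $\bt$ with an opening $\lambda$, then we call $(\bt,c)$ a \emph{challenge} of rank $\lambda(c)$, for each $c\in C$. If it responds with a reply $(s,i,\beta)$, then we call $(\bt,i)$ a challenge of rank $\beta$. Whenever $s\sqsubseteq t$ and $(s,i)$ is a ranked node with predecessor $(r,j)$, the pair $\ch_\bt(s,i)=(\bt\res r,j)$ is a challenge of the same rank as $(s,i)$. When $\tau$ responds to $\bt$ with $(s,i,\beta)$, we say that $(\bt,i)$ \emph{answers} $\ch_\bt(s,i)$. An answer has smaller rank than the challenge it answers, so we can recursively associate with each challenge the set
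\[
 Q(\bt,i)=U(\bt,i)\setminus\bigcup\{Q(\br,j)\mid(\br,j)\text{ answers }(\bt,i)\}.
\]
This set is open if the rank is $0$. By induction, if the rank is $\beta\ge1$, then it is the intersection of $U(\bt,i)$ with a $\Pii{\beta}$ set, and in particular it is $\Sig{\beta+1}$.

For each position $\bt$ at which $\tau$ plays an opening $\lambda$, put $Q_\bt=\prod_cQ(\bt,c)$. Only finitely many open sets have been chosen in $\bt$, so $U(\bt,c)=X_c$ for all but finitely many $c$. Writing the exceptional sets as countable unions of closed sets, we see that $Q_\bt$ is a countable union of hyperrectangles of class $\lambda$, whose sides are contained in those of $Q_\bt$. It is therefore enough to show that the hyperrectangles $Q_\bt$ are free and cover $S_0$.

Given $z\in Z_k$, put $x=\pi_k(z)$, and say that a position $\bt$ whose history has type $k$ is \emph{good} for $z$ if:
\begin{enumerate}
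\item[(a)] $w_t\sqsubset z$, and $x_i\in U(\bt,i)$ for all $i\in I_k$.
\item[(b)] $x_i\in Q(\ch_\bt(s,i))$ whenever $s\preceq t$ and $(s,i)$ is ranked.
\end{enumerate}
The continuity of $\pi_k$ and the finiteness of $I_{k,n}$ give the following.
\begin{itemize}
\item[$(*)$] Suppose that the first player is to move at a history $t$ of type $k$, that $x_i\in U_{(t,i)^*}$ for all $i\in I_k$, and that $w_{t^-}\sqsubset z$ if $t$ has a parent. Then some legal move yields a position satisfying (a).
\end{itemize}

\begin{lemma}\label{good}
If some position is good for $z\in Z_k$, then $k=0$ and $\pi_0(z)$ lies in one of the hyperrectangles $Q_\bt$.
\end{lemma}

\begin{proof}
Suppose that the conclusion fails. We show that every good position $\bt$ extends to a good position whose history has parent $t$. Iterating this yields a run against $\tau$ whose thread $\theta$ has type $k$ and satisfies $z_\theta=z$, which is impossible since $\tau$ is winning.

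If $\tau$ waits at $\bt$, simply apply $(*)$. Otherwise there is a challenge $(\bt,i)$ with $x_i\notin Q(\bt,i)$. Indeed, if $\tau$ plays an opening, then $k=0$, so $x\notin Q_\bt$ by assumption. If $\tau$ plays a reply $(s,i,\beta)$, then $x_i\in Q(\ch_\bt(s,i))$ by (b), and this set is disjoint from $Q(\bt,i)$.

As $x_i\in U(\bt,i)$, there is a challenge $(\br,j)$ answering $(\bt,i)$ such that $x_i\in Q(\br,j)\subseteq U(\br,j)$. The position $\br$ extends $\bt$, and the response of $\tau$ to $\br$ produces a history $t'$ with parent $t$. Moreover, $(t',i)^*=(r,j)$, and $(t',i')^*=(t,i')$ for all $i'\ne i$. So $(*)$ extends $\br$ to a position $\bt'$ with history $t'$ satisfying (a). The only ranked node of $t'$ is $(t',i)$, and $\ch_{\bt'}(t',i)=(\br,j)$, so (b) holds as well.
\end{proof}

For every $z\in Z_0$, $(*)$ yields a good position with empty history, so the hyperrectangles $Q_\bt$ cover $S_0$. Suppose that $Q_\bt$ is not free, and fix $z\in Z_1$ with $\pi_1(z)_d\in Q(\bt,\sigma(d))$ for all $d\in D$. Applying $(*)$ just after the opening that $\tau$ plays at $\bt$, we obtain a position that is good for $z$. This contradicts Lemma \ref{good}.
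\end{proof}

Our main dichotomy follows.

\begin{theorem}\label{main}
Suppose that $(S_0,S_1)$ is a pair over a sequence $(X_c)_{c\in C}$ of spaces, and either $S_0$ and $S_1$ are analytic or $\AD$ holds. Then exactly one of the following holds:
\begin{enumerate}
\item The pair $(S_0,S_1)$ is coverable.
\item There is a continuous homomorphism from $(\bbS_0,\bbS_1)$ to $(S_0,S_1)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Coverings pull back through continuous homomorphisms, so Proposition \ref{notcoverable} shows that the conditions are incompatible. By Proposition \ref{game}, it remains to see that the game is determined. Its moves come from a countable set, so this is the case under $\AD$. If $Z_0$ and $Z_1$ are closed, then (i) ensures that the first player wins every infinite run, so the game is closed.
\end{proof}

\section{Colorings and countable unions of hyperrectangles}\label{colorings}

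Given $2\le\xi<\omega_1$ and a countable set $D$ with at least two elements, consider the signature in which $C$ is a singleton and $\Lambda$ consists of the ordinals $1\le\eta<\xi$. Let $\bbH_{\xi,D}$ denote the corresponding set $\bbS_1$. It consists of injective sequences by Proposition \ref{threads}, so it is a Borel dihypergraph on a zero-dimensional Polish space.

\begin{theorem}\label{coloring}
Suppose that $H$ is a $D$-dimensional dihypergraph on a space $X$, and either $X$ and $H$ are analytic or $\AD$ holds. Then exactly one of the following holds:
\begin{enumerate}
\item There is a $\Del{\xi}$-measurable $\aleph_0$-coloring of $H$.
\item There is a continuous homomorphism from $\bbH_{\xi,D}$ to $H$.
\end{enumerate}
\end{theorem}

\begin{proof}
Condition (1) holds if and only if $X$ is covered by countably many $H$-independent sets in $\bigcup_{1\le\eta<\xi}\Pii{\eta}$. So apply Theorem \ref{main} to $(X,H)$.
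\end{proof}

The case $D=2$ is the first conjecture of \cite{LZ}. The second is the case of the next result in which $D=2$ and $\xi_0=\xi_1$.

\begin{theorem}\label{rectangles}
Suppose that $D$ is finite and non-empty, and $2\le\xi_d<\omega_1$ for all $d\in D$. There are zero-dimensional Polish spaces $\X_d$ and disjoint Borel sets $\bbS_0,\bbS_1\subseteq\prod_d\X_d$ with the following property. If $S_0$ and $S_1$ are subsets of a product $\prod_dX_d$ of spaces, and either both are analytic or $\AD$ holds, then exactly one of the following holds:
\begin{enumerate}
\item Some countable union of sets $\prod_dP_d$, with each $P_d$ in $\Sig{\xi_d}$, contains $S_0$ and misses $S_1$.
\item There are continuous maps $\phi_d\colon\X_d\to X_d$ whose product sends $\bbS_0$ into $S_0$ and $\bbS_1$ into $S_1$.
\end{enumerate}
\end{theorem}

\begin{proof}
Apply Theorem \ref{main} with $C=D$, $\sigma=\id$, and $\Lambda$ the set of all $\lambda$ such that $1\le\lambda(d)<\xi_d$ for all $d\in D$. Disjointness follows from Proposition \ref{threads}.
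\end{proof}

When $D$ is countably infinite, the choice $\Lambda=\{\lambda\}$ similarly characterizes separation by countable unions of hyperrectangles of any prescribed class $\lambda$. For closed hyperrectangles, this was done in \cite{CMS}, with no hypothesis on $S_1$. We next check that our theorem includes this feature, as well as the original dichotomy.

\begin{proposition}\label{leveltwo}
\
\begin{enumerate}
\item If $\Lambda$ contains only the constant function with value $1$, then Theorem \ref{main} holds for analytic $S_0$ and arbitrary $S_1$.
\item There is a continuous homomorphism from $\bbH_{D^\N}$ to every box-open dihypergraph $H\supseteq\bbH_{2,D}$.
\end{enumerate}
\end{proposition}

\begin{proof}
For (1), suppose that $(S_0,S_1)$ is not coverable, and fix a continuous map $\pi$ from a closed set $Z\subseteq\N^\N$ onto $S_0$. Let $Z'$ be the result of removing from $Z$ every $\calN_w$ for which $(\pi(\calN_w\cap Z),S_1)$ is coverable. Then $Z'$ is closed and non-empty. Whenever $\calN_w$ meets $Z'$, the least closed hyperrectangle containing $\pi(\calN_w\cap Z')$ is not free, so we can choose a witness to this in $S_1$. Let $S_1'$ be the countable set of these witnesses. By the Baire category theorem in $Z'$, the pair $(S_0,S_1')$ is not coverable, and Theorem \ref{main} applies to it.

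For (2), given a history $t$ of type $0$, let $e_n$ be obtained from $t$ by an opening followed by $n$ waits. The thread $(e_n)_{n\in\N}$ yields an element of $H$, so there are $n_d\in\N$ with $\prod_d\calN_{(e_{n_d},d)}\subseteq H$. Extend $e_{n_d}$ to $t_d$ by the reply $(e_0,d,0)$. Then $t_d$ has parent $t$, and its unique node has predecessor $(e_{n_d},d)$. Starting at $\emptyset$ and iterating the maps $t\mapsto t_d$ along an element of $D^\N$ produces a thread, and hence a branch. This defines the desired homomorphism.
\end{proof}

If $H$ is box open, then closures of $H$-independent sets are $H$-independent, and continuous pullbacks of $H$ are box open. The box-open dihypergraph dichotomy of \cite{CMS} for countable $D$, in both its analytic and its $\AD$ form, is therefore a consequence of the case $\xi=2$ of Theorem \ref{coloring} and Proposition \ref{leveltwo}. (As there, Hausdorff spaces are handled by pulling back to $\N^\N$.) Beyond the second level, some hypothesis on $H$ is unavoidable.

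\begin{proposition}[$\ZFC$]
If $\xi\ge3$, then there is a $D$-dimensional dihypergraph on $2^\N$ satisfying neither condition of Theorem \ref{coloring}.
\end{proposition}

\begin{proof}
Let $H$ consist of the non-constant sequences of elements of a Bernstein set $B$. No uncountable Borel set is $H$-independent, so (1) fails. If $\phi$ is as in (2), then the coordinates of the images of the elements of $\bbH_{\xi,D}$ form an analytic, hence countable, set $M\subseteq B$. The preimages under $\phi$ of the points of $M$ and of $2^\N\setminus M$ are then the fibers of a $\Del{3}$-measurable $\aleph_0$-coloring of $\bbH_{\xi,D}$, contradicting Proposition \ref{notcoverable}.
\end{proof}

\section{Generic codes}\label{generic}

Fix a compact space $Y$ and a countable base $\calV$ for $Y$ that contains $\emptyset$. A \emph{letter} is an element of $\calV\times\N\times2$. Let $G$ be the Polish space of infinite sequences of letters. For $g\in G$ and $y\in Y$, put
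\[
 \Phi_g(y)=\{(n,b)\mid\text{some letter $(V,n,b)$ with $y\in V$ occurs in $g$}\}.
\]
Each of the sets $\{(y,g)\mid(n,b)\in\Phi_g(y)\}$ is open in $Y\times G$. A \emph{refinement} of $G$ is the same set with a finer Polish topology. Refinements have the same Borel sets as $G$.

Below, $K$ and $L$ range over finite sequences of points of $Y$, and $u$ and $v$ over finite sequences of letters. A letter $(V,n,b)$ \emph{avoids} $K$ if no entry of $K$ lies in $\overline V$. A finite or infinite sequence \emph{extends $u$ off $K$} if it extends $u$ and all of its additional letters avoid $K$. Let $\calN_{u,K}$ be the set of $g\in G$ extending $u$ off $K$. This is a non-empty closed subset of $G$.

If $g\in\calN_{u,K}\cap\calN_{v,L}$ and $m\ge|u|,|v|$, then $g\in\calN_{g\res m,K\cat L}\subseteq\calN_{u,K}\cap\calN_{v,L}$. So the sets $\calN_{u,K}$ form a base for a topology, not in general metrizable, that is finer than that of $G$. \emph{From now on, Baire category in $G$ refers to this topology}, whereas Borel classes refer to $G$ or its refinements. The Baire category theorem holds, because a decreasing sequence of sets $\calN_{u_n,K_n}$ with $|u_n|\to\infty$ has non-empty intersection. Borel sets have the Baire property, because open subsets of $G$ remain open.

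For a Borel set $A\subseteq G$, define
\[
 F_{u,k}(A)=\{K\in Y^k\mid A\text{ is comeager in }\calN_{u,K}\},
\]
and say that $u$ \emph{secures} $A$ if $F_{u,k}(A)\neq\emptyset$ for some $k\in\N$. Then:
\begin{itemize}
\item[$(\dagger)$] $A$ is non-meager in $\calN_{u,K}$ if and only if some $v$ extending $u$ off $K$ secures $A$.
\end{itemize}
Indeed, if $A$ is non-meager in $\calN_{u,K}$, then it is comeager in some $\calN_{v,L}\subseteq\calN_{u,K}$, and we can lengthen $v$ so that $|v|\ge|u|$. Conversely, if $v$ extends $u$ off $K$, then $\calN_{v,K\cat L}\subseteq\calN_{u,K}\cap\calN_{v,L}$ for every $L$.

For the next two propositions, fix a space $X$, a refinement $G'$ of $G$, and a $\Pii{\eta}$ set $B\subseteq X\times G'$, where $1\le\eta<\omega_1$. We write $B_x$ for $\{g\mid(x,g)\in B\}$. The first is a topological version of the compactness argument of \cite{ShSl}. The choice of refinement has no effect on its conclusion.

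\begin{proposition}\label{compact}
If $E\subseteq Y^k$ is closed, then $\{x\in X\mid F_{u,k}(B_x)\cap E\ne\emptyset\}$ is $\Pii{\eta}$.
\end{proposition}

\begin{proof}
We use induction on $\eta$. Write the complement of $B$ as $\bigcup_nB_n$, where each $B_n$ is an open rectangle if $\eta=1$, and is $\Pii{\eta_n}$ for some $\eta_n<\eta$ otherwise. For each $v$, the set
\[
 X_v=\{x\in X\mid v\text{ secures }(B_n)_x\text{ for some }n\}
\]
is $\Sig{\eta}$. If $\eta=1$, this is because it is the union of the first sides of some of the rectangles $B_n$. Otherwise it follows from the induction hypothesis.

The set $W_v=\{K\in Y^k\mid v\text{ extends }u\text{ off }K\}$ is open, and $(\dagger)$ gives
\[
 Y^k\setminus F_{u,k}(B_x)=\bigcup\{W_v\mid x\in X_v\}.
\]
By compactness, $F_{u,k}(B_x)$ misses $E$ if and only if there is a finite set $J$ such that $E\subseteq\bigcup_{v\in J}W_v$ and $x\in\bigcap_{v\in J}X_v$. This is a $\Sig{\eta}$ condition on $x$.
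\end{proof}

Given $f\colon X\to Y$, let $T(B,u,k)$ be the set of $x\in X$ such that $F_{u,k}(B_x)$ is non-empty and $f(x)$ is an entry of each of its elements.

\begin{proposition}\label{selection}
The set $T=T(B,u,k)$ is the union of countably many sets of the form $T\cap P\cap f^{-1}(V)$, where $P\subseteq X$ is $\Pii{\eta}$ and $V\in\calV$, on each of which $f$ is $\Sig{\eta}$-measurable.
\end{proposition}

\begin{proof}
For non-empty $J\subseteq k$ and $V\in\calV$, let $E_{J,V}$ be the closed set of all $K\in Y^k$ that are constant on $J$ and satisfy $K(j)\notin V$ for all $j\notin J$. By Proposition \ref{compact}, the set $P_{J,V}=\{x\mid F_{u,k}(B_x)\cap E_{J,V}\ne\emptyset\}$ is $\Pii{\eta}$. Put $T_{J,V}=T\cap P_{J,V}\cap f^{-1}(V)$.

These sets cover $T$. Given $x\in T$, fix $K\in F_{u,k}(B_x)$, let $J=\{j\mid K(j)=f(x)\}$, and take $V$ to contain $f(x)$ but no other entry of $K$.

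If $x\in T_{J,V}$ and $K\in F_{u,k}(B_x)\cap E_{J,V}$, then $f(x)$ is an entry of $K$ lying in $V$, so $K(\min J)=f(x)$. Hence for closed $M\subseteq Y$ and $x\in T_{J,V}$,
\[
 f(x)\in M\iff F_{u,k}(B_x)\cap\{K\in E_{J,V}\mid K(\min J)\in M\}\ne\emptyset.
\]
By Proposition \ref{compact}, the right side is a $\Pii{\eta}$ condition on $x$.
\end{proof}

Call a countable family $\calA$ of subsets of $G$ \emph{grounded} if there is a map $o\colon\calA\to\omega_1$ such that each $A\in\calA$ is either of the form $\calN_u$, or is the complement of a union of sets $A'\in\calA$ with $o(A')<o(A)$. A countable union of grounded families is grounded, and a grounded family remains so on adding the complement of a union of its members. It follows that the sets belonging to grounded families are exactly the Borel sets.

The following is our version of the coding construction of \cite{ShSl}. We identify elements of $2^\N$ with their graphs.

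\begin{proposition}\label{coding}
Suppose that $\calA$ is grounded, $y\in Y$, and whenever $v$ secures a set $A\in\calA$, there is a sequence $L$ omitting $y$ such that $A$ is comeager in $\calN_{v,L}$. Then there is a map $\psi\colon2^\N\to G$ such that $\Phi_{\psi(z)}(y)=z$ for all $z\in2^\N$, and $\psi^{-1}(A)$ is clopen for all $A\in\calA$.
\end{proposition}

\begin{proof}
We can assume that $\calA$ is non-empty. Enumerate it as $(A_n)_{n\in\N}$. If $A\in\calA$ is not of the form $\calN_u$, call the sets $A'\in\calA$ with $o(A')<o(A)$ and $A'\cap A=\emptyset$ the \emph{rivals} of $A$. Their union is $G\setminus A$.

We construct $u_s$ and $K_s$ for $s\in2^{<\N}$, with $K_s$ omitting $y$, starting with $u_\emptyset=K_\emptyset=\emptyset$. Given $s\in2^n$, choose $v$ extending $u_s$ off $K_s\cat(y)$, and $L$ omitting $y$, as follows. If $A_n=\calN_u$ for some $u$, arrange that $|v|\ge|u|$, by padding with the letter $(\emptyset,0,0)$. Otherwise arrange that $A_n$ or one of its rivals is comeager in $\calN_{v,L}$. This is possible by $(\dagger)$ and our hypothesis, since one of these sets is non-meager in $\calN_{u_s,K_s\cat(y)}$. Now fix $V\in\calV$ containing $y$ whose closure contains no entry of $K_s\cat L$, and for $b<2$ put
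\[
 u_{s\cat(b)}=v\cat((V,n,b)),\qquad K_{s\cat(b)}=K_s\cat L.
\]
Writing $M_s=\calN_{u_s,K_s}$, we have $M_{s\cat(b)}\subseteq M_s\cap\calN_{v,L}$.

Define $\psi(z)=\bigcup_nu_{z\res n}$. The only letters of $\psi(z)$ whose open sets contain $y$ are the letters $(V,n,z(n))$ added above, so $\Phi_{\psi(z)}(y)=z$. It remains to show, by induction on $o(A_n)$, that $\psi(z)\in A_n$ if and only if $A_n$ is comeager in $M_{z\res(n+1)}$. This is clear if $A_n$ has the form $\calN_u$, so assume otherwise. If $A_n$ is not comeager in $M_{z\res(n+1)}$, then some rival $A_m$ is. As the sets $M_{z\res l}$ decrease, $A_m$ is non-meager in $M_{z\res(m+1)}$. By construction, $A_m$ is either meager or comeager in the latter set, so it is comeager there, and $\psi(z)\in A_m$ by induction. Conversely, if $\psi(z)\notin A_n$, then $\psi(z)$ lies in a rival $A_m$. By induction, $A_m$ is comeager in $M_{z\res l}$ for all large $l$, so $A_n$ is not comeager in $M_{z\res(n+1)}$.
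\end{proof}

\section{Decomposable functions}\label{decomposable}

Fix $1\le\alpha\le\beta<\omega_1$. Neither level nor decomposability is affected by enlarging the codomain, so we can assume that it is the Hilbert cube, and use the notation of \S\ref{generic}. Induction on $\alpha$ shows that $\Sig{1+\gamma}$-measurable functions pull $\Sig{1+\alpha}$ sets back to $\Sig{1+\gamma+\alpha}$ sets. Hence $(\alpha,\beta)$-decomposable functions have level $(\alpha,\beta)$.

Say that $f\colon X\to Y$ has \emph{uniform level $(\alpha,\beta)$} if for every $\Sig{1+\alpha}$ set $A\subseteq Y\times G$, there is a refinement $G'$ of $G$ such that $(f\times\id)^{-1}(A)$ is $\Sig{1+\beta}$ in $X\times G'$. This property passes to restrictions of $f$. Taking sections, we see that it implies that $f$ has level $(\alpha,\beta)$.

\begin{proposition}\label{uniform}
Every function of uniform level $(\alpha,\beta)$, on any space, is $(\alpha,\beta)$-decomposable.
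\end{proposition}

\begin{proof}
Let $f\colon X\to Y$ be such a function. The following contains the case $m=2$ of the conjecture, to which the finite case was reduced in \cite{GKN}.

\begin{lemma}\label{first}
The space $X$ is a countable union of $\Sig{1+\beta}$ sets, on each of which $f$ is $\Sig{\eta}$-measurable for some $\eta<1+\beta$.
\end{lemma}

\begin{proof}
The set $\{(y,g)\mid\Phi_g(y)=\emptyset\}$ is closed, hence $\Sig{1+\alpha}$. So there are a refinement $G'$, ordinals $\eta_n<1+\beta$, and $\Pii{\eta_n}$ sets $B_n\subseteq X\times G'$ such that
\[
 \{(x,g)\mid\Phi_g(f(x))=\emptyset\}=\bigcup_nB_n.
\]
Suppose that $K\in F_{u,k}((B_n)_x)$. Then $f(x)$ is an entry of $K$. For otherwise we could append to $u$ a letter $(V,0,0)$ avoiding $K$ with $f(x)\in V$, and obtain a non-empty basic subset of $\calN_{u,K}$ disjoint from $(B_n)_x$. Hence
\[
 T(B_n,u,k)=\{x\mid F_{u,k}((B_n)_x)\ne\emptyset\},
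\]
which is $\Pii{\eta_n}$ by Proposition \ref{compact}. These sets cover $X$, since $\calN_{\emptyset,(f(x))}\subseteq\bigcup_n(B_n)_x$, so that some $(B_n)_x$ is non-meager. Now apply Proposition \ref{selection} to each of them, noting that the sets $f^{-1}(V)$ are $\Sig{1+\beta}$.
\end{proof}

If $\alpha=1$, we are done. So assume that $\alpha\ge2$. By passing to the pieces given by Lemma \ref{first}, we can also assume that $f$ is $\Sig{\eta}$-measurable for some $\eta<1+\beta$.

Let $\rho$ be the least ordinal with $\rho+\alpha>\beta$. Then $1\le\rho\le\beta$, and $\beta=\rho+\delta$ for some $\delta<\alpha$. Fix a set $A_0\subseteq2^\N$ that is $\Sig{1+\alpha}$ but not $\Sig{1+\delta}$. The map $(y,g)\mapsto\Phi_g(y)$ is continuous on the set of pairs that it sends into $2^\N$. So there is a $\Sig{1+\alpha}$ set $A\subseteq Y\times G$ such that
\[
 \Phi_g(y)\in2^\N\implies\bigl((y,g)\in A\iff\Phi_g(y)\in A_0\bigr).
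\]
Fix a refinement $G'$ for which $S=(f\times\id)^{-1}(A)$ is $\Sig{1+\rho+\delta}$ in $X\times G'$.

\begin{lemma}\label{family}
After further refining $G'$, we can find a countable family $\calB$ of subsets of $X\times G'$ such that:
\begin{enumerate}
\item[(a)] Each member of $\calB$ is $\Pii{1+\gamma}$ for some $\gamma<\rho$.
\item[(b)] If $\chi\colon2^\N\to X\times G'$ is any map under which all members of $\calB$ have open preimages, then $\chi^{-1}(S)$ is $\Sig{1+\delta}$.
\item[(c)] The family $\{B_x\mid B\in\calB\}$ is grounded for every $x\in X$.
\end{enumerate}
\end{lemma}

\begin{proof}
Every $\Sig{1+\rho+\delta}$ set admits a family satisfying (a) and (b), by induction on $\delta$. For $\delta=0$, it is a countable union of sets as in (a). For $\delta>0$, it is a countable union of complements of $\Sig{1+\rho+\delta_n}$ sets with $\delta_n<\delta$, and we take the union of their families.

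Next, every $\Pii{\zeta}$ set $B$ belongs to a countable family satisfying (c), each of whose members is either $\Pii{\zeta}$ or of the form $X\times A'$ with $A'$ Borel. If $\zeta=1$, write the complement of $B$ as a union of open rectangles $O_n\times A'_n$, fix a grounded family containing every $A'_n$, and take $B$ together with the products of $X$ with the members of this family. If $\zeta>1$, write the complement of $B$ as a countable union of sets of lower multiplicative class, and add $B$ to the union of their families.

Apply this to each member of a family satisfying (a) and (b) for $S$, and take the union. To restore (a), refine $G'$ so that the countably many Borel sets $A'$ that occur become closed.
\end{proof}

We claim that the sets $T(B,u,k)$, for $B\in\calB$, cover $X$. If $x$ is in none of them, then Proposition \ref{coding} applies to $\calA=\{B_x\mid B\in\calB\}$ and $y=f(x)$. Let $\psi$ be the resulting map, and put $\chi(z)=(x,\psi(z))$. Then $\chi^{-1}(S)=A_0$, so (b) implies that $A_0$ is $\Sig{1+\delta}$, a contradiction.

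Finally, suppose that $B\in\calB$ is $\Pii{1+\gamma}$, where $\gamma<\rho$, so that $\gamma+\alpha\le\beta$. A point $x$ lies in $T(B,u,k)$ if and only if $F_{u,k}(B_x)\ne\emptyset$ and
\[
 \forall V\in\calV\ \bigl(f(x)\notin V\text{ or }F_{u,k}(B_x)\cap(Y\setminus V)^k=\emptyset\bigr).
\]
By Proposition \ref{compact}, this set is therefore $\Pii{\zeta}$, where $\zeta=\max\{\eta,1+\gamma+1\}$. As $\gamma+1<\gamma+\alpha\le\beta$, we have $\zeta<1+\beta$. So Proposition \ref{selection} writes $T(B,u,k)$ as a countable union of $\Sig{1+\beta}$ subsets of $X$ on which $f$ is $\Sig{1+\gamma}$-measurable.
\end{proof}

As in \cite{GKN}, uniformity on analytic spaces comes from Louveau's separation theorem. We use it in the following parametrized form.

\begin{theorem}[Louveau \cite{Lou}]\label{louveau}
Suppose that $1\le\xi<\omega_1$, $W$ and $Z$ are Polish spaces, and $S_0,S_1\subseteq W\times Z$ are analytic. Suppose also that for each $z\in Z$, some $\Sig{\xi}$ subset of $W$ contains $\{w\mid(w,z)\in S_0\}$ and misses $\{w\mid(w,z)\in S_1\}$. Then there is a finer Polish topology on $Z$ for which some $\Sig{\xi}$ subset of $W\times Z$ contains $S_0$ and misses $S_1$.
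\end{theorem}

(The lightface theorem provides a code for a separating set that is $\Delta^1_1$ in $z$ and a fixed parameter. Such codes can be selected by a Borel function of $z$, which becomes continuous in a finer Polish topology.)

\begin{theorem}\label{decomposability}
Suppose that $1\le\alpha\le\beta<\omega_1$, $X$ and $Y$ are spaces, and either $X$ is analytic or $\AD$ holds. Then a function $f\colon X\to Y$ has level $(\alpha,\beta)$ if and only if it is $(\alpha,\beta)$-decomposable.
\end{theorem}

\begin{proof}
By Proposition \ref{uniform}, it is enough to show that if $f$ has level $(\alpha,\beta)$, then it has uniform level $(\alpha,\beta)$. Fix a $\Sig{1+\alpha}$ set $A\subseteq Y\times G$, and put $S_0=(f\times\id)^{-1}(A)$ and $S_1=(X\times G)\setminus S_0$.

Suppose first that $X$ is analytic, and let $W$ be its completion. As $f$ is Borel, $S_0$ and $S_1$ are analytic subsets of $W\times G$. For each $g\in G$, the set $\{x\mid(x,g)\in S_0\}$ is the preimage under $f$ of a $\Sig{1+\alpha}$ set, so it is the trace on $X$ of a $\Sig{1+\beta}$ subset of $W$. Theorem \ref{louveau} therefore yields the required refinement.

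Suppose now that $\AD$ holds. We show that $S_0$ is already $\Sig{1+\beta}$ in $X\times G$. If not, then the one-dimensional case of Theorem \ref{rectangles}, with $\xi=1+\beta$, gives a continuous map $\phi$ from a Polish space to $X\times G$ that sends $\bbS_k$ into $S_k$ for both $k<2$. The projection $X'$ of its image to $X$ is analytic, so $f\res X'$ is $(\alpha,\beta)$-decomposable by the first case. The same is then true of $(f\res X')\times\id_G$, so $S_0\cap(X'\times G)$ is $\Sig{1+\beta}$ in $X'\times G$. Its preimage under $\phi$ is a $\Sig{1+\beta}$ set containing $\bbS_0$ and missing $\bbS_1$, contradicting Proposition \ref{notcoverable}.
\end{proof}

The decomposability conjecture is the case in which $X$ is analytic, $\alpha=m-1$, and $\beta=n-1$. The Jayne--Rogers theorem and its extension under $\AD$ in \cite{CMS} are the case $\alpha=\beta=1$.

\end{document}
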